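\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}

\title{Dense lattices have few symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a densest lattice sphere packing in $\R^N$ has at most
$\exp(C\log^6N)$ automorphisms. More generally, a lattice with minimum distance
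$\lambda$ and covering radius $\rho$ has at most
$\exp(C(\rho/\lambda)^2\log^6N)$ automorphisms, which is sharp up to the power
of $\log N$. It follows that the orbit saving of Venkatesh and of Abuya,
Gargava and Zhao is at most quasi-polynomial for every choice of finite group.
We also show that, in any lattice, an orbit of minimal vectors has at most
$\exp(C\sqrt N\log^4N)$ elements. The proof applies the reverse Minkowski
theorem to the ring generated by an abelian group of symmetries.
\end{abstract}

\paragraph*{Statement on AI use.}
This paper was produced by an AI system. It has not been refereed.

\section{Introduction}

For a lattice $\Lambda\subset\R^N$, let $\lambda(\Lambda)$ be the length of a
shortest nonzero vector and let $\rho(\Lambda)$ be the covering radius. Let
$\Aut(\Lambda)$ be the finite group of linear isometries preserving $\Lambda$.
The density of $\Lambda$ is that of the packing by balls of radius
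$\lambda(\Lambda)/2$ centered at its points. We call $\Lambda$ densest if it
attains the largest lattice density $\Delta_N^{\rm lat}$.

Symmetry has long been a guide in the search for dense packings. The lattice
$E_8$ and the Leech lattice have very large automorphism groups, and many
other good lattices have been built from group
representations~\cite{BarnesWall,Gross}. Symmetry also drives several
improvements of the Minkowski--Hlawka bound $\Delta_N^{\rm lat}\ge2^{-N}$.
Gaborit and Z\'emor~\cite{GaboritZemor} gained a factor of order $N$ from a
cyclic group, and Vance~\cite{Vance} used the Hurwitz units.
Venkatesh~\cite{Venkatesh} gained a factor of order $N\log\log N$ from roots of
unity, and Gargava~\cite{Gargava} treated finite subgroups of division
algebras. After Klartag~\cite{Klartag} proved
$\Delta_N^{\rm lat}\ge cN^2\,2^{-N}$, Abuya, Gargava and Zhao~\cite{AGZ} ran his
process with Venkatesh's symmetries and obtained $cN^2\log\log N\,2^{-N}$ in
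infinitely many dimensions. Gargava, Gr\"obner and Simkin~\cite{GGS} extended
this to all large dimensions.

In these averaging arguments an entire orbit of short vectors is avoided at the
cost of avoiding one vector, so the saving is the size of an orbit. Finite
subgroups of $\operatorname{GL}_N(\Z)$ can have order as large as $2^NN!$. It is
therefore natural to ask whether a better choice of group could improve the
Minkowski--Hlawka bound exponentially, and whether the densest lattices in high
dimensions can have exponentially many symmetries. We show that the large
groups required for either purpose do not act on dense lattices.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that every lattice $\Lambda\subset\R^N$,
$N\ge2$, satisfies
\[
        \log|\Aut(\Lambda)|
        \le C\left(\frac{\rho(\Lambda)}{\lambda(\Lambda)}\right)^2\log^6N.
\]
In particular, every densest lattice in $\R^N$ has at most $\exp(3C\log^6N)$
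automorphisms.
\end{theorem}

Density alone does not bound the order of the group. The orthogonal sum of a
densest lattice of minimum distance one with $\Z^k$, where $k\approx N/\log N$,
has density $2^{-O(N)}$ and exponentially many automorphisms. The next theorem
says that such excess symmetry is always confined to a small part of the space.

\begin{theorem}\label{thm:dense}
For every $a\ge1$ there is a constant $C_a$ with the following property. Let
$\Lambda\subset\R^N$, $N\ge2$, have density at least $2^{-aN}$. Then there is an
$\Aut(\Lambda)$-invariant subspace $W$ with $\dim W\ge4N/5$ on which
$\Aut(\Lambda)$ acts through a group of order at most $\exp(C_a\log^6N)$.
Moreover, every minimal vector $x$ with $\dist(x,W)<\|x\|/2$ has an orbit of
size at most $\exp(C_a\log^6N)$.
\end{theorem}

The condition on $x$ holds for all directions outside a set of exponentially
small measure. A group acting freely on nonzero vectors, as
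in~\cite{Venkatesh,Gargava,AGZ}, acts faithfully on $W$. So does any group whose
nonidentity elements fix subspaces of dimension less than $4N/5$. Thus orbit
saving can contribute at most a quasi-polynomial factor to a lower bound for
$\Delta_N^{\rm lat}$.

There is a parallel question for kissing numbers. The Barnes--Wall lattices
have $\exp(\Theta(\log^2N))$ minimal vectors, which form a single orbit.
Laarhoven and Kominers~\cite{LK} recently constructed lattices with at least
$e^{2\sqrt N}$ minimal vectors; see also Bennett, Hhan, Li and
Stephens-Davidowitz~\cite{BHLS}. It is open whether the number can be
exponential~\cite{BGS}. Our method shows that an exponential example would need
exponentially many orbits.

\begin{theorem}\label{thm:orbit}
There is a universal constant $C$ such that, for every lattice
$\Lambda\subset\R^N$, $N\ge2$, and every nonzero $x\in\Lambda$,
\[
        \log|\Aut(\Lambda)\cdot x|
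        \le C\,\frac{\|x\|}{\lambda(\Lambda)}\sqrt N\log^4N.
\]
In particular, if $\Aut(\Lambda)$ is transitive on the minimal vectors, then the
kissing number of $\Lambda$ is at most $\exp(C\sqrt N\log^4N)$.
\end{theorem}

These results are obstructions. We do not improve the lower bound on
$\Delta_N^{\rm lat}$, and we do not decide whether a densest lattice can have
superpolynomially many automorphisms.

The closest earlier arguments known to us concern extremal lattices in a fixed
dimension. There one splits a lattice along an automorphism of prime order,
bounds the index of the resulting orthogonal sum, and compares the two pieces
with Hermite's constant; see Nebe~\cite{Nebe}. Our gluing inequality carries out
such a splitting along all the characters of an abelian group at once. We also
use two substantial theorems as black boxes. One is the reverse Minkowski
theorem of Regev and Stephens-Davidowitz~\cite{RSD}. The other is a theorem of
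Sabatini~\cite{Sabatini} on nilpotent subgroups, which rests on the
classification of finite simple groups and is needed only for groups that are
not nilpotent.

The idea of the proof is as follows. An abelian group $A$ of automorphisms cuts
the space into isotypic pieces. By Minkowski's theorem, a lattice of minimum
distance one in a piece of small dimension is much sparser, per dimension, than
a dense lattice in $\R^N$. A dense $\Lambda$ must therefore be glued from its
pieces with a very large index. This index is limited by the congruences
between the characters of $A$, which are measured by the discriminant of the
ring $R$ generated by $A$. Hence $R$ has a large discriminant. We then regard
$R$ itself as a Euclidean lattice. Its covolume is large and the elements of
$A$ are short vectors in it, so the reverse Minkowski theorem says that there
are few of them.

The letters $c,C$ denote positive universal constants that may differ at each
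occurrence. Logarithms are natural. From now on $N\ge2$ is an upper bound for
the rank of every lattice considered.

\begin{remark}[Sharpness]
Let $L$ be a densest lattice of rank $N/k$. We recall below that
$\rho(L)\le\frac32\lambda(L)$. The orthogonal sum of $k$ copies of $L$ has
$(\rho/\lambda)^2\le9k/4$ and at least $2^kk!$ automorphisms. Thus
Theorem~\ref{thm:main} is sharp up to logarithmic factors for $(\rho/\lambda)^2$
ranging from $1$ to $N$.
\end{remark}

\section{Lattices and their quotients}

\subsection{The canonical filtration and the reverse Minkowski theorem}

Covolumes and automorphism groups are always taken in the real span of the
lattice. By a \emph{quotient} of $\Lambda$ we mean a nonzero lattice
$\Lambda/M$, where $M$ is a primitive sublattice, identified with the orthogonal
projection of $\Lambda$ onto $M^\perp$. Then
$\covol(\Lambda)=\covol(M)\covol(\Lambda/M)$. We use Minkowski's first theorem in
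the form
\begin{equation}\label{eq:minkowski}
        \lambda(L)^2\le k\covol(L)^{2/k}
        \qquad\text{for every lattice $L$ of rank $k\ge1$.}
\end{equation}

Plot the points $(\rank M,\log\covol M)$ for all sublattices $M\subset\Lambda$.
By Stuhler~\cite{Stuhler} and Grayson~\cite{Grayson}, each vertex of their lower
convex hull comes from a unique sublattice, and these sublattices form a chain
of primitive sublattices
\[
        0=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_\ell=\Lambda.
\]
This is the \emph{canonical filtration}. By uniqueness, each $\Lambda_i$ is
invariant under $\Aut(\Lambda)$. Put $k_i=\rank(\Lambda_i/\Lambda_{i-1})$ and
$s_i=\covol(\Lambda_i/\Lambda_{i-1})^{1/k_i}$. Then $s_1<\dots<s_\ell$ and
$\prod_is_i^{k_i}=\covol(\Lambda)$.

\begin{lemma}\label{lem:filtration}
Let $1\le i\le\ell$.
\begin{itemize}
\item[(i)] Every rank-$k$ sublattice of $\Lambda/\Lambda_{i-1}$ has covolume at
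least $s_i^k$.
\item[(ii)] Every rank-$k$ quotient of $\Lambda_i$ has covolume at most $s_i^k$.
\end{itemize}
\end{lemma}

\begin{proof}
All plotted points lie on or above the line of slope $\log s_i$ through the
points of $\Lambda_{i-1}$ and $\Lambda_i$. For (i), apply this to the preimage in
$\Lambda$ of the given sublattice. For (ii), apply it to the kernel of the
quotient map.
\end{proof}

\begin{theorem}[Regev and Stephens-Davidowitz~\cite{RSD}]\label{thm:reverse}
Let $L$ be a lattice of rank $n$ all of whose sublattices have covolume at least
one, and let $\tau=10(\log n+2)$. Then
$\sum_{x\in L}e^{-\pi\tau^2\|x\|^2}\le3/2$.
\end{theorem}

\begin{lemma}[Short vectors in a quotient]\label{lem:count}
For $1\le i\le\ell$ and $b>0$,
\[
        \log\#\{x\in\Lambda/\Lambda_{i-1}:\|x\|\le b\}
        \le C\,\frac{b^2}{s_i^2}\log^2N.
\]
\end{lemma}

\begin{proof}
If $b<s_i$, then Lemma~\ref{lem:filtration}(i) with $k=1$ shows that only the
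zero vector is counted. Otherwise, apply Theorem~\ref{thm:reverse} to
$s_i^{-1}(\Lambda/\Lambda_{i-1})$, as Lemma~\ref{lem:filtration}(i) allows. The
count is at most $\frac32\exp(\pi\tau^2b^2/s_i^2)$, and the factor $\frac32$ is
absorbed because $b\ge s_i$.
\end{proof}

\subsection{The symmetry bound}

Define the scale-invariant quantity
\[
        \kappa(\Lambda)=\frac1{\lambda(\Lambda)^2}\,
        \sup_Q\ \rank(Q)\covol(Q)^{2/\rank(Q)},
\]
where $Q$ runs over the quotients of $\Lambda$. Up to a constant, the supremum is
the familiar volumetric lower bound for the squared covering radius; see Kannan
and Lov\'asz~\cite{KannanLovasz} and Dadush and Regev~\cite{DadushRegev}.
Indeed, a quotient has covering radius at most $\rho(\Lambda)$, and the unit ball
of $\R^k$ has volume at most $(2\pi e/k)^{k/2}$. Hence
\begin{equation}\label{eq:kappa-rho}
        \kappa(\Lambda)\le2\pi e\,\rho(\Lambda)^2/\lambda(\Lambda)^2.
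\end{equation}
Also, Lemma~\ref{lem:filtration}(ii) and
$\lambda(\Lambda_i)\ge\lambda(\Lambda)$ give
\begin{equation}\label{eq:kappa-slope}
        \kappa(\Lambda_i)\le Ns_i^2/\lambda(\Lambda)^2.
\end{equation}

All three theorems of the introduction follow from the next one, whose proof
occupies Sections~\ref{sec:rings}--\ref{sec:general}.

\begin{theorem}[Symmetry bound]\label{thm:technical}
Every lattice $\Lambda$ of rank between $1$ and $N$ satisfies
\[
        \log|\Aut(\Lambda)|\le C\kappa(\Lambda)\log^6N.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality follows from Theorem~\ref{thm:technical}
and~\eqref{eq:kappa-rho}. For the last assertion we recall an argument of
Rogers~\cite{Rogers}. Let $\Lambda$ be densest, and suppose that some
$v\in\frac13\Lambda$ has $\dist(v,\Lambda)\ge\lambda(\Lambda)$. Then
$\Lambda\cup(\Lambda+v)\cup(\Lambda-v)$ is a lattice with the same minimum
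distance and three times the density, which is impossible. So every point of
$\frac13\Lambda$ is within $\lambda(\Lambda)$ of $\Lambda$, and
$\rho(\Lambda)\le\frac13\rho(\Lambda)+\lambda(\Lambda)$. Thus
$\rho(\Lambda)\le\frac32\lambda(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Scale so that $\lambda(\Lambda)=1$, and put $K=2\pi e\,4^{a-1}$. The density
assumption gives $N\covol(\Lambda)^{2/N}\le K$, that is,
\[
        \prod_{i=1}^\ell(Ns_i^2)^{k_i}\le K^N.
\]
By~\eqref{eq:minkowski} applied to $\Lambda_1$, we have $Ns_i^2\ge Ns_1^2\ge1$
for every $i$. Let $j$ be the largest index with $Ns_j^2\le K^5$; it exists
because $Ns_1^2\le K$. The displayed inequality gives $\sum_{i>j}k_i\le N/5$.
Let $W$ be the span of $\Lambda_j$. By~\eqref{eq:kappa-slope} and
Theorem~\ref{thm:technical},
\[
        \log|\Aut(\Lambda_j)|\le CK^5\log^6N.
\]
This proves the first assertion. Now let $x$ be a minimal vector with
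$\dist(x,W)<1/2$. If $h\in\Aut(\Lambda)$ acts trivially on $W$, then
$\|hx-x\|\le2\dist(x,W)<1$, so $hx=x$. The orbit of $x$ therefore has at most
$|\Aut(\Lambda_j)|$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
Scale so that $\lambda(\Lambda)=1$. Given $s>0$, let $j$ be the number of indices
with $s_i\le s$. Write $x=x'+x''$, where $x'$ lies in the span of $\Lambda_j$ and
$x''$ is orthogonal to it. The orbit of $x'$ has at most $|\Aut(\Lambda_j)|$
elements. The orbit of $x''$ consists of vectors of $\Lambda/\Lambda_j$ of length
at most $\|x\|$. Theorem~\ref{thm:technical}, \eqref{eq:kappa-slope} and
Lemma~\ref{lem:count} give
\[
        \log|\Aut(\Lambda)\cdot x|
        \le CNs^2\log^6N+C\,\frac{\|x\|^2}{s^2}\log^2N.
\]
This remains true if $j=0$ or $j=\ell$, when one of the two orbits is $\{0\}$.
Take $s^2=\|x\|/(\sqrt N\log^2N)$.
\end{proof}

\begin{remark}
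If $\Lambda$ has rank $N$ and $\Aut(\Lambda)$ acts irreducibly on
$\Lambda\otimes\Q$, then $\ell=1$. In terms of the Hermite invariant
$\gamma(\Lambda)=\lambda(\Lambda)^2/\covol(\Lambda)^{2/N}$,
Theorem~\ref{thm:technical} then reads
\[
        \gamma(\Lambda)\,\log|\Aut(\Lambda)|\le CN\log^6N.
\]
\end{remark}

\section{Rings of symmetries}\label{sec:rings}

In this section $A$ is a finite abelian group. We show that if $A$ acts on a
dense lattice, then some quotient of the group ring $\Z[A]$ has a large
discriminant.

\subsection{Character rings as Euclidean lattices}

Extend each character $\chi:A\to\C^\times$ linearly to $\Z[A]$. For a nonempty
Galois-stable set $S$ of characters, define
\[
        R_S=\{(\chi(a))_{\chi\in S}:a\in\Z[A]\}\subset\C^S.
\]
We give $\C^S$ the norm $\|z\|^2=\sum_{\chi\in S}|z_\chi|^2$. Each $g\in A$ gives
a vector of squared length $|S|$ in $R_S$, and multiplication by this vector is
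an isometry of $R_S$.

Let $X$ be the Galois orbit of a character of order $m$. Then $|X|=\varphi(m)$,
and $R_X$ is the Dedekind domain $\Z[\zeta_m]$, placed in $\C^X$ by all of its
complex embeddings. So $\covol(R_X)^2$ is the absolute value of the discriminant
of $\Q(\zeta_m)$. By~\cite[Proposition~2.7]{Washington},
\begin{equation}\label{eq:disc}
        \covol(R_X)^{2/|X|}=m\prod_{p\mid m}p^{-1/(p-1)}.
\end{equation}
The algebra $\Q[A]$ is the product of the fields $R_X\otimes\Q$ over all Galois
orbits $X$. Hence $R_S$ has finite index in the orthogonal sum of the $R_X$ with
$X\subset S$. In particular, it is a lattice of rank $|S|$.

\begin{lemma}[Cyclotomic discriminants]\label{lem:cyclotomic}
If $X$ is a Galois orbit with $|X|\le N$, then
\[
        |X|\le C\log N\cdot\covol(R_X)^{2/|X|}.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:disc} and $|X|\le m$, it suffices to show that
\[
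        \sum_{p\mid m}\frac{\log p}{p-1}\le\log y+O(1),
        \qquad\text{where }y=2+\log N.
\]
The primes $p\le y$ contribute at most $\log y+O(1)$ by Mertens' theorem. For
$p>y$ we have $\log p\le2\log(p-1)$. Since
$\prod_{p\mid m}(p-1)\le\varphi(m)\le N$, these primes contribute at most
$2\log N/(y-1)\le2$.
\end{proof}

Now let $X_1,\dots,X_h$ be distinct Galois orbits, in a fixed order. Let $J_j$
be the ideal of $\Z[A]$ on which all characters in $X_1\cup\dots\cup X_{j-1}$
vanish, with $J_1=\Z[A]$. Let $I_j$ be its image in $R_{X_j}$. This is a nonzero
ideal, and we put
\[
        q_j=[R_{X_j}:I_j].
\]
The coordinate projection from $R_{X_1\cup\dots\cup X_j}$ to
$R_{X_1\cup\dots\cup X_{j-1}}$ is onto and has kernel $0\oplus I_j$. By
induction,
\begin{equation}\label{eq:ring-covolume}
        \covol(R_{X_1\cup\dots\cup X_j})=\prod_{i=1}^jq_i\covol(R_{X_i}).
\end{equation}

\subsection{The gluing inequality}

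Let $A$ act by isometries on a lattice $L$ of rank $n$, where $1\le n\le N$. The
action need not be faithful. Let $X_1,\dots,X_h$ be the Galois orbits of
characters occurring in $L\otimes\C$, and put $d_j=|X_j|$. All characters in
$X_j$ have the same multiplicity $r_j$. We order the orbits so that
\[
        r_1\ge r_2\ge\dots\ge r_h\ge1,
\]
and define $J_j$, $I_j$ and $q_j$ for this order. The real span of $L$ is an
orthogonal sum $V_1\oplus\dots\oplus V_h$ of subspaces spanned by lattice
vectors, where $\dim V_j=r_jd_j$ and $\Z[A]$ acts on $V_j$ through $R_{X_j}$.

\begin{lemma}[Gluing inequality]\label{lem:glue}
We have
\[
        \frac{\lambda(L)^{2n}}{\covol(L)^2}
        \le\prod_{j=1}^h(r_jd_j)^{r_jd_j}q_j^{2r_j}.
\]
\end{lemma}

\begin{proof}
Let $L_j=L\cap(V_1\oplus\dots\oplus V_j)$, let $\pi_j$ be the orthogonal
projection onto $V_j$, and set $P_j=\pi_jL_j$. Then $P_j=L_j/L_{j-1}$, so
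\[
        \covol(L)=\prod_{j=1}^h\covol(P_j).
\]
An element $a\in J_j$ acts as zero on $V_1,\dots,V_{j-1}$. For $x\in L_j$ we
therefore have $a\pi_jx=ax\in L$. Thus
\[
        I_jP_j\subset L.
\]
The module $P_j$ is finitely generated and torsion-free of rank $r_j$ over the
Dedekind domain $R_{X_j}$. It is therefore projective, and
$[P_j:I_jP_j]=q_j^{r_j}$. Applying~\eqref{eq:minkowski} to the lattice $I_jP_j$,
which has rank $r_jd_j$, gives
\[
        \lambda(L)^{2r_jd_j}\le(r_jd_j)^{r_jd_j}q_j^{2r_j}\covol(P_j)^2.
\]
Multiply these inequalities over $j$.
\end{proof}

The same indices $q_j$ appear in~\eqref{eq:ring-covolume} and in
Lemma~\ref{lem:glue}, but with different exponents. We match them by sorting the
characters into layers. For $1\le t\le r_1$, let $S_t$ be the set of characters
of multiplicity at least $t$ in $L\otimes\C$. Then $\sum_t|S_t|=n$.

\begin{proposition}[A layer of large discriminant]\label{prop:layer}
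Let $K=n\covol(L)^{2/n}/\lambda(L)^2$. There is an integer $t$ with
$1\le t\le r_1$ such that
\[
        \covol(R_{S_t})^{2/|S_t|}\ge\frac{cn}{tK\log N}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cyclotomic}, $d_j^{d_j}\le T^{d_j}\covol(R_{X_j})^2$ with
$T=C\log N$. Also, $r^r\le e^rr!=\prod_{t=1}^r(et)$ for every positive integer
$r$. Lemma~\ref{lem:glue} now gives
\[
        \left(\frac nK\right)^n
        \le\prod_{j=1}^h\prod_{t=1}^{r_j}
        (etT)^{d_j}\bigl(q_j\covol(R_{X_j})\bigr)^2.
\]
Since the multiplicities are nonincreasing, each $S_t$ has the form
$X_1\cup\dots\cup X_j$. Exchanging the two products and
using~\eqref{eq:ring-covolume}, we obtain
\[
        \left(\frac nK\right)^n
        \le\prod_{t=1}^{r_1}
        \left(etT\covol(R_{S_t})^{2/|S_t|}\right)^{|S_t|}.
\]
The exponents on the right sum to $n$, so one of the bases is at least $n/K$.
\end{proof}

\section{Counting commuting symmetries}\label{sec:abelian}

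We next count the elements of $A$ as short vectors of the ring found above. This
gives a subgroup of small index that fixes part of the space. Repeating the step
bounds the order of $A$.

\subsection{A subgroup with a fixed subspace}

\begin{proposition}[Index versus fixed dimension]\label{prop:step}
Let a finite abelian group $A$ act by isometries on a lattice $L$ of rank $n$,
where $1\le n\le N$, and let $K=n\covol(L)^{2/n}/\lambda(L)^2$. There are an
integer $f\ge1$ and a subgroup $A'\le A$ such that $A'$ acts trivially on an
$f$-dimensional subspace of the span of $L$ and
\[
        \log[A:A']\le CK\,\frac fn\log^3N.
\]
\end{proposition}

\begin{proof}
Choose $t$ by Proposition~\ref{prop:layer}, and write $S=S_t$. Consider the
canonical filtration
\[
        0=M_0\subset M_1\subset\dots\subset M_\ell=R_S
\]
of the Euclidean lattice $R_S$, with associated numbers $s_1<\dots<s_\ell$. The
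largest of these is at least their weighted geometric mean, so
\begin{equation}\label{eq:last-slope}
        s_\ell^2\ge\covol(R_S)^{2/|S|}\ge\frac{cn}{tK\log N}.
\end{equation}

Multiplication by an element of $A$ is an isometry of $R_S$, so it preserves
$M_{\ell-1}$. Hence $M_{\ell-1}\otimes\Q$ is a proper ideal of $R_S\otimes\Q$.
This algebra is the product of the fields $R_X\otimes\Q$ over the Galois orbits
$X\subset S$, and an ideal is the product of some of the factors. Let
$S'\ne\varnothing$ be the union of the remaining orbits. Distinct factors are
orthogonal, so projection orthogonal to $M_{\ell-1}$ is restriction to the
coordinates in $S'$. Thus, as Euclidean lattices,
\[
        R_S/M_{\ell-1}=R_{S'}.
\]

Let $A'=\bigcap_{\chi\in S'}\ker\chi$. The image of $A$ in $R_{S'}$ consists of
$[A:A']$ distinct vectors, each of squared length $|S'|$. By
Lemma~\ref{lem:count} and~\eqref{eq:last-slope},
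\[
        \log[A:A']\le C\,\frac{|S'|}{s_\ell^2}\log^2N
        \le CK\,\frac{t|S'|}n\log^3N.
\]
Every character in $S'$ has multiplicity at least $t$ in $L\otimes\C$. So the
fixed space of $A'$ has dimension at least $f=t|S'|$.
\end{proof}

\subsection{The bound for abelian groups}

Proposition~\ref{prop:step} makes progress only if the subspace it produces is
not already fixed by $A$. We ensure this by applying it to $(1-g)\Lambda$ for a
suitable $g\in A$. This is where quotients of $\Lambda$ enter.

\begin{proposition}[Abelian groups]\label{prop:abelian}
Let $\Lambda$ have rank between $1$ and $N$. Every abelian subgroup
$A\le\Aut(\Lambda)$ satisfies
\[
        \log|A|\le C\kappa(\Lambda)\log^4N.
\]
\end{proposition}

\begin{proof}
Let $V$ be the span of $\Lambda$, let $m(A)$ be the codimension of the fixed
space $V^A$, and put $H_m=\sum_{i=1}^m1/i$. We prove by induction on $m=m(A)$
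that
\begin{equation}\label{eq:induction}
        \log|A|\le C_0\kappa(\Lambda)H_m\log^3N
\end{equation}
for a universal constant $C_0$. This suffices because $H_m\le1+\log N$. If
$m=0$, then $A$ is trivial.

Suppose that $m\ge1$. Counted with multiplicity, $V\otimes\C$ contains $m$
nontrivial characters, and each differs from $1$ on at least half of $A$. Hence
there is a $g\in A$ for which
\[
        U=(1-g)V
\]
has dimension $n\ge m/2$. Since $g$ is orthogonal, $U^\perp=\ker(1-g)$. This
subspace is spanned by lattice vectors and contains $V^A$. The orthogonal
projection $Q$ of $\Lambda$ onto $U$ is therefore a quotient of $\Lambda$.

Set $L=(1-g)\Lambda=(1-g)Q$. This is a sublattice of $\Lambda$ spanning $U$, and
it is $A$-invariant because $A$ is abelian. We have
$\lambda(L)\ge\lambda(\Lambda)$. Since $1-g$ has operator norm at most $2$, we
also have $\covol(L)\le2^n\covol(Q)$. Consequently,
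\[
        \frac{n\covol(L)^{2/n}}{\lambda(L)^2}\le4\kappa(\Lambda).
\]
Proposition~\ref{prop:step} gives $f\ge1$ and a subgroup $A'$ that fixes an
$f$-dimensional subspace of $U$ pointwise. As $n\ge m/2$, it satisfies, for a
suitable universal $C_0$,
\[
        \log[A:A']\le C_0\kappa(\Lambda)\frac fm\log^3N
        \le C_0\kappa(\Lambda)(H_m-H_{m-f})\log^3N.
\]
The group $A'$ also fixes $V^A$, which is orthogonal to $U$. Thus
$m(A')\le m-f$. Adding the inductive bound for $\log|A'|$
proves~\eqref{eq:induction}.
\end{proof}

\section{From abelian groups to arbitrary groups}\label{sec:general}

Two group-theoretic reductions remain, and each costs a factor of $\log N$. The
first is a standard argument, which we include.

\begin{lemma}[Nilpotent linear groups]\label{lem:nilpotent}
Let $P$ be a finite nilpotent group acting faithfully on a complex vector space
of dimension at most $N$. Then $P$ has an abelian subgroup $A$ with
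\[
        \log|P|\le(1+\log_2N)\log|A|.
\]
\end{lemma}

\begin{proof}
Let $A$ be maximal among the normal abelian subgroups of $P$. We claim that $A$
equals its centralizer $C_P(A)$. Otherwise the nontrivial normal subgroup
$C_P(A)/A$ of the nilpotent group $P/A$ contains a nonidentity central element
$xA$. Then $\langle A,x\rangle$ is a larger normal abelian subgroup.

Let $S$ be the set of characters of $A$ occurring in the representation, so
$|S|\le N$. By faithfulness, $S$ generates the character group of $A$. Choose
generators $\chi_1,\dots,\chi_b\in S$, each outside the subgroup generated by
its predecessors. Then $b\le\log_2|A|$. Conjugation by $P$ permutes $S$. An
element of $P$ that fixes $\chi_1,\dots,\chi_b$ fixes every character of $A$, so
it centralizes $A$ and lies in $A$. Therefore $[P:A]\le N^b$, which gives the
claim.
\end{proof}

\begin{theorem}[Sabatini~\cite{Sabatini}]\label{thm:sabatini}
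There is a universal constant $c>0$ such that every finite group $G$ of order at
least $3$ has a nilpotent subgroup, of class at most two, whose order is at
least $|G|^{c/\log\log|G|}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Let $G=\Aut(\Lambda)$. By~\eqref{eq:minkowski} we have $\kappa(\Lambda)\ge1$, so
we may assume that $|G|\ge3$. Minkowski's lemma says that reduction modulo $3$
is injective on finite groups of integer matrices. Thus $|G|\le3^{N^2}$ and
$\log\log|G|\le C\log N$.

By Theorem~\ref{thm:sabatini}, there is a nilpotent subgroup $P\le G$ with
$\log|G|\le C\log N\cdot\log|P|$. By Lemma~\ref{lem:nilpotent}, there is an
abelian subgroup $A\le P$ with $\log|P|\le C\log N\cdot\log|A|$. Finally,
Proposition~\ref{prop:abelian} gives
\[
        \log|G|\le C\log^2N\cdot\log|A|\le C\kappa(\Lambda)\log^6N.\qedhere
\]
\end{proof}

\end{document}
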